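\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\setlist[enumerate]{itemsep=3pt,topsep=5pt,parsep=0pt}

\title{\textbf{The Asymptotic Aharoni--Berger--Guo--Kotlar Conjecture\\ for Matroids of Subexponential Rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharoni, Berger, Guo, and Kotlar proposed an analogue of K\H{o}nig's
edge-coloring theorem for $k\ge2$ matroids on a common ground set: if each
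matroid can be partitioned into $D$ independent sets, then the ground set can
be partitioned into $(k-1)D+1$ common independent sets. The known general
bound is $k(D-1)+1$. In this paper, we show that
$(k-1)D+O_k(D^{2/3}\log^{1/3}n)$ colors suffice on a ground set of size $n$,
even for list coloring. This proves the conjecture asymptotically, for every
$k$, whenever one of the matroids has rank $\exp(o(D))$. For matroids of
arbitrary rank, lists of size $(k-1+\varepsilon)D$ suffice to color all
elements except a proportion exponentially small in $D$. The coefficient
$k-1$ is optimal when $k-1$ is a prime power. The proof uses linear
programming and a potential defined by the principal partitions of the
matroids.
\end{abstract}

\section{Introduction}\label{s:intro}
\subsection{Preliminaries}\label{s:prelim}

Every matroid considered here has a finite ground set. Let $M$ be a matroid
on $E$ with rank function $r$. Its restriction to $X\subseteq E$ is $M|X$,
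and the contraction of $X$ is $M/X$. A \emph{loop} is an element of rank zero.
For $x\in\RR^E$ we write $x(X)=\sum_{e\in X}x_e$, and $\ind_X$ is the
indicator vector of $X$. We put
\begin{align*}
 P(M)&=\{x\in\RR_{\ge0}^E:x(X)\le r(X)\text{ for all }X\subseteq E\},\\
 B(M)&=\{x\in P(M):x(E)=r(E)\}.
\end{align*}
If $M$ is loopless, its \emph{chromatic number} $\chi(M)$ is the least number
of independent sets that partition $E$.

Let $M_1,\ldots,M_k$ be loopless matroids on $E$. A \emph{common independent
set} is a set independent in every $M_i$. A coloring of a subset of $E$ is
\emph{proper} if each color class is a common independent set. The least
number of colors in a proper coloring of $E$ is $\chi(M_1,\ldots,M_k)$. Given
a list $L(e)$ of colors for each $e\in E$, an \emph{$L$-coloring} of a subset
of $E$ gives each of its elements $e$ a color from $L(e)$. The \emph{list
chromatic number} $\chi_\ell(M_1,\ldots,M_k)$ is the least $q$ such that $E$
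has a proper $L$-coloring whenever all lists have size at least $q$. It is at
least $\chi(M_1,\ldots,M_k)$.

We use the notation $[k]=\{1,\ldots,k\}$, $z_+=\max\{z,0\}$,
$X+e=X\cup\{e\}$, and $X-e=X\setminus\{e\}$. Logarithms have base
$\mathrm e$.

\subsection{Background and main results}\label{ss:background}

Suppose that $\max_i\chi(M_i)=D$. Then at least $D$ colors are needed, and
the problem is to find the least coefficient of $D$ in an upper bound. The
stars in the $k$ sides of a $k$-partite hypergraph define $k$ partition
matroids on its edges. In this case $D$ is the maximum degree and
$\chi(M_1,\ldots,M_k)$ is the chromatic index, which equals $D$ for $k=2$ by
K\H{o}nig's theorem.

In 2006, Aharoni and Berger~\cite{AB06} proved that $2D$ colors suffice for
any two matroids, and they conjectured that $D+1$ colors suffice. Aharoni,
Berger, Guo, and Kotlar~\cite{ABGK25} used topological methods to treat any
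number of matroids.

\begin{theorem}[\cite{ABGK25}]\label{thm:abgk}
If $M_1,\ldots,M_k$ are loopless matroids on the same ground set and
$\chi(M_i)\le D$ for all $i$, then $\chi_\ell(M_1,\ldots,M_k)\le(2k-1)D$.
\end{theorem}

Aharoni, Berger, Jo\'o, Kotlar, and Ziv~\cite{ABJKZ26} recently lowered the
coefficient to $k$.

\begin{theorem}[\cite{ABJKZ26}]\label{thm:sum}
If $M_1,\ldots,M_k$ are loopless matroids on the same ground set, then
$\chi(M_1,\ldots,M_k)\le1+\sum_{i=1}^k(\chi(M_i)-1)$.
\end{theorem}

The bound in \textbf{Theorem~\ref{thm:sum}} also holds for list
coloring~\cite{List26}. In the other direction, suppose that $k-1$ is a prime
power. The $k$ parallel classes of the affine plane of order $k-1$ define $k$
partition matroids of rank $k-1$ on its points. Replace each point by $t$
parallel copies. Then $D=(k-1)t$, and no two of the $(k-1)^2t$ elements can
share a color. Thus $(k-1)D$ colors may be necessary.

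The Aharoni--Berger--Guo--Kotlar conjecture~\cite{ABGK25} states that this
example is essentially the worst one: for $k\ge2$,
\begin{equation}\label{eq:conjecture}
 \chi(M_1,\ldots,M_k)\le(k-1)\max_{i\in[k]}\chi(M_i)+1.
\end{equation}
The coefficient $k-1$ is conjectured again in~\cite{ABJKZ26}. For $k=2$,
Arndt, Moseley, Pruhs, Swamy, and Zlatin~\cite{AMPSZ26} obtained
$(1+\varepsilon)D$ colors when $D$ is large in terms of $\varepsilon$ and
$\log|E|$.

The weighted fractional version of~\eqref{eq:conjecture}, also conjectured
in~\cite{ABGK25}, says that the relaxation $\bigcap_iP(M_i)$ has integrality
gap at most $k-1$. It was proved for $k=2$ by Edmonds~\cite{Edm70}, for $k=3$
by Linhares, Olver, Swamy, and Zenklusen~\cite{LOSZ20}, and for partition
matroids in~\cite{FKS93,CL12}. For general $k$, Cong and Zhao~\cite{CZ26}
bounded the gap by $k-1+\frac1k$. A bound on the gap does not by itself give
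a coloring with the same coefficient, since the common independent sets in a
fractional coloring overlap.

In this paper, we obtain the conjectured coefficient for every $k$, with an
error term that depends only logarithmically on the size of the ground set.

\begin{theorem}\label{thm:main}
For every integer $k\ge2$ there is $C_k>0$ such that the following holds. If
$M_1,\ldots,M_k$ are loopless matroids on a set of $n\ge2$ elements and
$\chi(M_i)\le D$ for all $i$, then
\begin{equation}\label{eq:main}
 \chi_\ell(M_1,\ldots,M_k)\le(k-1)D+C_kD^{2/3}(\log n)^{1/3}.
\end{equation}
\end{theorem}

If one of the matroids has rank $r$, then $n\le Dr$. The right-hand side
of~\eqref{eq:main} is therefore $(k-1+o(1))D$ whenever $D\to\infty$ and
$\log r=o(D)$. This includes the case $r=D$, which arises in Rota's basis
conjecture, and the affine-plane example above. We deduce
\textbf{Theorem~\ref{thm:main}} from a statement with no restriction on the
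ground set.

\begin{theorem}\label{thm:almost}
For every integer $k\ge2$ there is $c_k\ge1$ such that the following holds.
Let $0<\eta\le\varepsilon\le\frac12$ and
$D\ge c_k\varepsilon^{-3}\log(1/\eta)$. Let $M_1,\ldots,M_k$ be loopless
matroids on $E$ with $\chi(M_i)\le D$ for all $i$, and suppose that
$|L(e)|\ge(k-1+\varepsilon)D$ for all $e\in E$. Then some set of at least
$(1-\eta)|E|$ elements has a proper $L$-coloring.
\end{theorem}

We do not prove the additive constant in~\eqref{eq:conjecture}. Nor do we
color the last $\eta|E|$ elements within $(k-1+\varepsilon)D$ colors when all
the ranks are exponential in $D$ or larger.

\subsection{Overview of the proof}\label{ss:outline}

We use the colors one at a time and measure the set $A$ of remaining elements
by a number $\Psi(A)$, which is a smoothed version of $\max_i\chi(M_i|A)$. A
color available to every element should decrease $\Psi$ by almost
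$\frac1{k-1}$. The next lemma gives such a function.

\begin{lemma}\label{lem:potential}
Let $k\ge2$, and let $M_1,\ldots,M_k$ be loopless matroids on a set $E$ of
$n\ge1$ elements with $\chi(M_i)\le D$ for all $i$. Let $m$ be a positive
integer, let $0<\alpha\le1$, and put $s=kn(1+\alpha)^{-m}$. There is a
nondecreasing function $\Psi:2^E\to[0,(1+\alpha)D]$ with $\Psi(\emptyset)=0$
such that every $A\subseteq E$ has the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\Psi(A)<64km$, then there is $A'\subseteq A$ with
$|A\setminus A'|\le s$ and $\chi(M_i|A')\le128km$ for all $i$.
\item If $\Psi(A)\ge64km$, then at least one of the following holds.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Some $e\in A$ satisfies $\Psi(A)-\Psi(A-e)\ge\frac{63km}{s}$.
\item Whenever $\pi>0$ and $(E_c)_{c\in C}$ is a nonempty finite family of
subsets of $E$ covering each element of $A$ at least $\pi|C|$ times, there
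are common independent sets $I_c\subseteq A\cap E_c$ such that
\begin{equation}\label{eq:drift}
 \frac1{|C|}\sum_{c\in C}\bigl(\Psi(A)-\Psi(A\setminus I_c)\bigr)
 \ge\frac{\pi}{k-1}\left(1-4\sqrt{\frac{km}{\Psi(A)}}\right).
\end{equation}
\end{enumerate}
\end{enumerate}
\end{lemma}

Given \textbf{Lemma~\ref{lem:potential}}, we reveal the colors in a random
order. In case~(a) we discard an element, which can happen only rarely. In
case~(b) we use the next color. Once $\Psi$ is small, part~(i) and
\textbf{Theorem~\ref{thm:abgk}} complete the coloring. The plan of removing
rounded common independent sets and then coloring a sparse remainder also
appears, for two matroids, in~\cite{AMPSZ26}.

The proof of \textbf{Lemma~\ref{lem:potential}} has three parts.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textbf{Section~\ref{s:rounding}} rounds a point of $\bigcap_iP(M_i)$
to a common independent set, losing a factor of at most $k-1$ in weight. We
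follow the fractional local ratio method used for hypergraphs by Chan and
Lau~\cite{CL12}; the counting at a vertex of the relaxation goes back
to~\cite{Fur81,FKS93}. To adapt the method to matroids, we leave a separate
copy of each postponed element in each matroid.

\item \textbf{Section~\ref{s:density}} gives each element a density in each
matroid, using the principal partition (see~\cite{Fuj09}). The function
$\Psi$ is a scaled $\ell_m$-norm of these densities. The effects of deleting
different elements need not add up. We show that they nearly do within a
\emph{thin} set, that is, a set whose deletion leaves every part of the
principal partition almost as well spanned as before.

\item \textbf{Section~\ref{s:thin}} finds a set that is thin and sparse in
all $k$ matroids and carries its share of a prescribed weight. For this we
use the iterative refinement technique of~\cite{LOSZ20} with a rule for
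dropping constraints as in~\cite{BF81}. We then apply the rounding of
\textbf{Section~\ref{s:rounding}} inside this set.
\end{enumerate}

The standard tools are collected in \textbf{Section~\ref{s:aux}}.
\textbf{Sections~\ref{s:rounding}--\ref{s:thin}} prove
\textbf{Lemma~\ref{lem:potential}}, and \textbf{Section~\ref{s:proof}} proves
\textbf{Theorems~\ref{thm:main} and~\ref{thm:almost}}.

\section{Auxiliary Lemmas}\label{s:aux}

We begin with two theorems of Edmonds.

\begin{theorem}[\cite{Edm65,Edm70}]\label{thm:edmonds}
Let $M$ be a matroid on $E$ with rank function $r$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For a positive integer $d$, the set $E$ is a union of $d$ independent
sets if and only if $|X|\le d\,r(X)$ for all $X\subseteq E$.
\item $P(M)$ is the convex hull of the indicator vectors of the independent
sets.
\end{enumerate}
\end{theorem}

The next three lemmas are standard, and we give their short proofs.

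\begin{lemma}\label{lem:chain}
Let $M$ be a matroid with rank function $r$, and let $F_1,\ldots,F_l$ be
disjoint subsets of its ground set. Put $B_j=F_1\cup\dots\cup F_j$, with
$B_0=\emptyset$, and let $r_j$ be the rank function of $(M|B_j)/B_{j-1}$. For
every $X\subseteq B_l$,
\begin{align}
 \sum_{j=1}^lr_j(X\cap F_j)&\le r(X),\label{eq:chain-rank}\\
 \sum_{j=1}^l\bigl(r_j(F_j)-r_j(X\cap F_j)\bigr)&\ge r(B_l)-r(X).
 \label{eq:chain-corank}
\end{align}
Equality holds in~\eqref{eq:chain-rank} if $X$ is one of the sets $B_j$.
\end{lemma}

\begin{proof}
Submodularity gives $r_j(X\cap F_j)\le r(X\cap B_j)-r(X\cap B_{j-1})$.
Summing over $j$ proves~\eqref{eq:chain-rank}. The identity
$r_j(F_j)=r(B_j)-r(B_{j-1})$ gives the statement about equality and, together
with~\eqref{eq:chain-rank}, gives~\eqref{eq:chain-corank}.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $x\in P(M)$ and $Z=\{e:x_e>0\}$. There are disjoint nonempty subsets of
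$Z$, called blocks, such that $x(Y)\ge1$ for every block $Y$ and the
following holds. If $z$ vanishes outside $Z$ and $z(Y)=0$ for every block
$Y$, then $x\pm tz\in P(M)$ for all sufficiently small $t>0$.
\end{lemma}

\begin{proof}
Call $X\subseteq Z$ tight if $x(X)=r(X)$. By submodularity, unions and
intersections of tight sets are tight. Take a maximal chain
$\emptyset=X_0\subsetneq\dots\subsetneq X_l$ of tight sets, and let the
blocks be the sets $X_j\setminus X_{j-1}$. The sum of $x$ over a block is a
positive integer. If $X$ is tight, then so are $X\cup X_l$ and
$X_{j-1}\cup(X\cap X_j)$. By maximality of the chain, $X$ is a union of
blocks, and hence $z(X)=0$. The rank inequalities for the other subsets of
$Z$, and the nonnegativity constraints on $Z$, are strict at $x$. They remain
valid for small $t$, and the rank inequalities for subsets of $Z$ imply all
the others.
\end{proof}

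\begin{lemma}\label{lem:order}
Order $N$ objects uniformly at random, where $q$ of the objects are marked.
Let $R_j$ be the number of marked objects among the last $N-j$. Let
$0\le T<N$ be an integer, let $0<\alpha<1$, and put $\mu=\frac{q(N-T)}N$.
Then
\[
 \PP\left(R_j<(1-\alpha)\frac{q(N-j)}N\text{ for some }0\le j\le T\right)
 \le\exp\left(-\frac{\alpha^2\mu}2\right).
\]
\end{lemma}

\begin{proof}
The sequence $Z_j=\frac{N-T}{N-j}R_j$, $0\le j\le T$, is a martingale with
$Z_T=R_T$. The event in question is that $Z_j<(1-\alpha)\mu$ for some $j$. By
Doob's maximal inequality for the submartingale $\exp(-\alpha Z_j)$, its
probability is at most $\exp(\alpha(1-\alpha)\mu)\,\EE\exp(-\alpha R_T)$. The
expectation of a convex function of a sample sum is no larger without
replacement than with replacement~\cite[Theorem~4]{Hoe63}. Therefore
$\EE\exp(-\alpha R_T)\le\exp(\mu(\mathrm e^{-\alpha}-1))
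\le\exp(-\alpha\mu+\frac{\alpha^2\mu}2)$, and the bound follows.
\end{proof}

\section{Constructing heavy common independent sets}\label{s:rounding}

\begin{proposition}\label{prop:rounding}
Let $k\ge2$, let $M_1,\ldots,M_k$ be matroids on $E$, and let
$x\in\bigcap_iP(M_i)$. For every $w\in\RR_{\ge0}^E$, there is a common
independent set $I$ with $w(I)\ge\frac{w\cdot x}{k-1}$.
\end{proposition}

We prove a more general statement, in which the matroids have to agree only
on a subset of $E$. An \emph{instance} consists of matroids $M_1,\ldots,M_k$
on $E$, vectors $w_1,\ldots,w_k\in\RR^E$, and a set $A\subseteq E$ of
\emph{shared} elements. For $S\subseteq A$, put
\[
 f_i(S)=\max\{w_i(J):J\text{ is independent in }M_i,\ J\cap A=S\},
\]
with $f_i(S)=-\infty$ if $S$ is dependent in $M_i$. Let $\mathcal R$ be the
polytope of all $(x^1,\ldots,x^k)\in\prod_iP(M_i)$ such that
$x^1_e=\dots=x^k_e$ for every $e\in A$. We denote this common value by $x_e$.
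Finally, put
\begin{equation}\label{eq:values}
 F(S)=\sum_{i=1}^k\bigl(f_i(S)-f_i(\emptyset)\bigr),\qquad
 V=\max_{\mathcal R}\sum_{i=1}^k\bigl(w_i\cdot x^i-f_i(\emptyset)\bigr).
\end{equation}

The functions $f_i$ are $\mathrm M^\natural$-concave in the sense of discrete
convex analysis~\cite{Mur03}. We need only the following consequence.

\begin{lemma}\label{lem:marginal}
If $S\subseteq A$ and $e\in A\setminus S$, then
$f_i(S+e)+f_i(\emptyset)\le f_i(S)+f_i(\{e\})$.
\end{lemma}

\begin{proof}
We may assume that $S+e$ is independent in $M_i$. Let $J$ and $J_0$ attain
$f_i(S+e)$ and $f_i(\emptyset)$. If $J_0+e$ is independent, the sets $J-e$
and $J_0+e$ prove the inequality. Otherwise $J_0+e$ contains a unique circuit
$Y$, and $e\in Y$. Since $J-e$ does not span $e$, it fails to span some
$a\in Y-e$. We have $a\in J_0$, so $a\notin A$. The sets $J-e+a$ and
$J_0-a+e$ are independent, meet $A$ in $S$ and $\{e\}$, and have total weight
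$w_i(J)+w_i(J_0)$.
\end{proof}

\begin{lemma}\label{lem:vertex}
If $A\ne\emptyset$ and $(x^1,\ldots,x^k)$ is a vertex of $\mathcal R$, then
some $e\in A$ has $x_e=0$ or $x_e\ge\frac1{k-1}$.
\end{lemma}

\begin{proof}
Suppose that $0<x_e<\frac1{k-1}$ for all $e\in A$. Apply
\textbf{Lemma~\ref{lem:blocks}} to each $x^i$, and let $\mathcal Y_i$ be the
family of its blocks that are contained in $A$. Each such block has at least
$k$ elements, so $|\mathcal Y_i|\le\frac{|A|}k$. Consider the equations
\begin{equation}\label{eq:kernel}
 z(Y)=0\qquad(i\in[k],\ Y\in\mathcal Y_i)
\end{equation}
in the unknown $z\in\RR^A$. There are at most $|A|$ of them. If there are
exactly $|A|$, then each $\mathcal Y_i$ partitions $A$, so the equations for
$i=1$ and those for $i=2$ have the same sum. In either case,
\eqref{eq:kernel} has a solution $z\ne0$.

For each $i$, extend $z$ to $z^i\in\RR^E$ as follows. In each block of $x^i$
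not contained in $A$, choose one element outside $A$ and give it the value
that makes the sum over the block zero. Give all other elements outside $A$
the value zero. By \textbf{Lemma~\ref{lem:blocks}}, both points
$(x^i\pm tz^i)_{i\in[k]}$ lie in $\mathcal R$ for small $t>0$. This is
impossible at a vertex.
\end{proof}

\begin{lemma}\label{lem:local-ratio}
In every instance, some $S\subseteq A$ satisfies $F(S)\ge\frac V{k-1}$.
\end{lemma}

\begin{proof}
We use induction on $|A|$. If $A=\emptyset$, then $V=0$ by
\textbf{Theorem~\ref{thm:edmonds}}(ii). Otherwise, let $(x^1,\ldots,x^k)$ be
a vertex of $\mathcal R$ attaining $V$, and take $e$ from
\textbf{Lemma~\ref{lem:vertex}}. If $x_e=0$, delete $e$ from $A$ and from all
the matroids. This does not decrease $V$ and does not change $F$ on subsets
of $A-e$, so the induction hypothesis applies.

Assume now that $x_e\ge\frac1{k-1}$. Then $e$ is not a loop of any $M_i$, so
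the numbers
\[
 g_i=f_i(\{e\})-f_i(\emptyset),\qquad g=\sum_{i=1}^kg_i
\]
are finite.

\par\smallskip\emph{The sign of $g$.}
Write each $x^i$ as a convex combination of indicator vectors of independent
sets of $M_i$. Replace each set $J$ containing $e$ by a set attaining
$f_i((J\cap A)-e)$. By \textbf{Lemma~\ref{lem:marginal}}, the new set has
weight at least $w_i(J)-g_i$. The resulting vectors vanish at $e$ and are
unchanged on $A-e$, so they form a point of $\mathcal R$. Its objective value
is at least $V-gx_e$. Hence $g\ge0$.

\par\smallskip\emph{Postponing $e$.}
Form a new instance with the same matroids and shared set $A-e$ by adding
$g-g_i$ to the coordinate $e$ of $w_i$ for every $i$. We mark its quantities
by primes. For $S\subseteq A-e$,
\begin{equation}\label{eq:new-f}
 f_i'(S)=\max\{f_i(S),\,f_i(S+e)+g-g_i\}.
\end{equation}
In particular, $f_i'(\emptyset)=f_i(\emptyset)+g$. The point
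$(x^1,\ldots,x^k)$ is still feasible, and the added weights sum to $(k-1)g$.
Thus
\[
 V'\ge V+(k-1)gx_e-kg\ge V-(k-1)g.
\]
By induction, there is $S\subseteq A-e$ such that
\begin{equation}\label{eq:induction}
 F'(S)\ge\frac V{k-1}-g.
\end{equation}
Since $F'(S)$ is finite, $S$ is a common independent set.

\par\smallskip\emph{Deciding whether to add $e$.}
Put $h_i=g_i-(f_i(S+e)-f_i(S))$ and $h=\sum_ih_i$. By
\textbf{Lemma~\ref{lem:marginal}}, $h_i\in[0,\infty]$.
Equation~\eqref{eq:new-f} gives
$f_i'(S)-f_i'(\emptyset)=f_i(S)-f_i(\emptyset)-\min\{g,h_i\}$, so
\[
 F'(S)=F(S)-\sum_{i=1}^k\min\{g,h_i\}\le F(S)-\min\{g,h\}.
\]
We also have $F(S+e)=F(S)+g-h$. Consequently,
\[
 \max\{F(S),F(S+e)\}=F(S)+g-\min\{g,h\}\ge F'(S)+g.
\]
By~\eqref{eq:induction}, one of $S$ and $S+e$ has the required value.
\end{proof}

\begin{proof}[Proof of \textbf{Proposition~\ref{prop:rounding}}]
Apply \textbf{Lemma~\ref{lem:local-ratio}} with $A=E$, $w_1=w$, and
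$w_2=\dots=w_k=0$. Then $V\ge w\cdot x$. Moreover, $F(S)=w(S)$ if $S$ is a
common independent set, and $F(S)=-\infty$ otherwise.
\end{proof}

\section{Partitioning a matroid by densities}\label{s:density}

In this section, $M$ is a loopless matroid on $E$ with rank function $r$, and
$m$ is a positive integer. Let $A\subseteq E$ be nonempty. Let $\delta_1$ be
the maximum of $\frac{|X|}{r(X)}$ over nonempty $X\subseteq A$, and let $F_1$
be an inclusion-maximal set attaining it. For nonempty
$X\subseteq A\setminus F_1$, maximality gives
$|X|<\delta_1(r(X\cup F_1)-r(F_1))$. Thus $(M|A)/F_1$ is loopless, and all
its ratios are smaller than $\delta_1$.

Repeating this step in the contraction, we obtain the \emph{principal
partition} $A=F_1\cup\dots\cup F_l$ and numbers
$\delta_1>\dots>\delta_l\ge1$. In the notation of
\textbf{Lemma~\ref{lem:chain}}, the matroid $N_j=(M|B_j)/B_{j-1}$ satisfies
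\begin{equation}\label{eq:uniform}
 |F_j|=\delta_jr_j(F_j),\qquad |X|\le\delta_jr_j(X)\quad(X\subseteq F_j).
\end{equation}
Equivalently, the all-ones vector on $F_j$ belongs to $\delta_jB(N_j)$. The
\emph{density} of an element $e\in F_j$ is $d^A(e)=\delta_j$. We define
\[
 \phi_M(A)=\sum_{e\in A}d^A(e)^m,\qquad \phi_M(\emptyset)=0.
\]
To compare the values of $\phi_M$ on different sets, we use
\[
 \nu_t(A)=\max_{X\subseteq A}\bigl(|X|-t\,r(X)\bigr)\qquad(t\ge0).
\]

\begin{lemma}\label{lem:integral}
For every $A\subseteq E$,
\begin{equation}\label{eq:integral}
 \phi_M(A)=m(m+1)\int_0^\infty t^{m-1}\nu_t(A)\,dt.
\end{equation}
In particular, $\phi_M$ is nondecreasing.
\end{lemma}

\begin{proof}
Both sides vanish if $A=\emptyset$. Otherwise, for $X\subseteq A$,
equations~\eqref{eq:chain-rank} and~\eqref{eq:uniform} give
\[
 |X|-t\,r(X)\le\sum_{j=1}^l\bigl(|X\cap F_j|-t\,r_j(X\cap F_j)\bigr)
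 \le\sum_{e\in X}\left(1-\frac t{d^A(e)}\right).
\]
Equality holds throughout when $X$ is the union of the parts with
$\delta_j\ge t$. Hence $\nu_t(A)=\sum_{e\in A}(1-t/d^A(e))_+$. Now use
$\int_0^dt^{m-1}(1-t/d)\,dt=\frac{d^m}{m(m+1)}$. The last assertion holds
because each $\nu_t$ is nondecreasing.
\end{proof}

By~\eqref{eq:uniform}, every $X\subseteq F_j$ satisfies
$|F_j\setminus X|\ge\delta_j(r_j(F_j)-r_j(X))$. A thin set is one whose
deletion almost preserves these inequalities.

\begin{definition}\label{def:thin}
Let $K\ge0$. A set $Q\subseteq A$ is \emph{$K$-thin in $M|A$} if, for every
$j\in[l]$ and every $X\subseteq F_j$,
\[
 |F_j\setminus(Q\cup X)|\ge(\delta_j-K)\bigl(r_j(F_j)-r_j(X)\bigr).
\]
\end{definition}

Subsets of a $K$-thin set are $K$-thin. Every one-element subset of $A$ is
$1$-thin, because $r_j(F_j)-r_j(X)$ is either zero or at least one.

\begin{lemma}\label{lem:deletion}
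If $I$ is $K$-thin in $M|A$, then
\begin{equation}\label{eq:deletion}
 \phi_M(A)-\phi_M(A\setminus I)\ge(m+1)\sum_{e\in I}\bigl(d^A(e)-K\bigr)_+^m.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t\ge0$, and let $B=\{e\in A:d^A(e)\ge t+K\}$. Then $B=B_h$ for some
$0\le h\le l$. Let $X\subseteq A\setminus I$ attain $\nu_t(A\setminus I)$. By
submodularity, \eqref{eq:chain-corank}, and
\textbf{Definition~\ref{def:thin}},
\begin{align*}
 t\bigl(r(X\cup B)-r(X)\bigr)&\le t\bigl(r(B)-r(X\cap B)\bigr)\\
 &\le\sum_{j=1}^h(\delta_j-K)\bigl(r_j(F_j)-r_j(X\cap F_j)\bigr)
 \le|B\setminus(I\cup X)|.
\end{align*}
Since $X\cap I=\emptyset$, we have
$|X\cup B|=|X|+|I\cap B|+|B\setminus(I\cup X)|$. Therefore
\[
 \nu_t(A)\ge|X\cup B|-t\,r(X\cup B)
 \ge\nu_t(A\setminus I)+|\{e\in I:t\le d^A(e)-K\}|.
\]
Multiply by $m(m+1)t^{m-1}$, integrate, and apply~\eqref{eq:integral}.
\end{proof}

\section{Selecting a thin set and decreasing the potential}\label{s:thin}

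\subsection{Rounding in several base polytopes}

Let $A$ be a finite set. A \emph{constraint} consists of a matroid $N$ on a
nonempty set $F\subseteq A$, a real number $\tau>0$, and a sign. For
$y\in[0,1]^A$, define $\widehat y\in[0,1]^F$ by $\widehat y_e=y_e$ if the
sign is positive and by $\widehat y_e=1-y_e$ if it is negative. The vector
$y$ \emph{satisfies} the constraint if $\widehat y\in\tau B(N)$. We write
$r_N$ for the rank function of $N$.

\begin{lemma}\label{lem:refinement}
Suppose that $y\in[0,1]^A$ satisfies a finite family of constraints, and that
each element belongs to at most $b$ of their ground sets. For every
$w\in\RR^A$, there is $z\in\{0,1\}^A$ such that $w\cdot z\ge w\cdot y$, such
that $z_e=y_e$ whenever $y_e\in\{0,1\}$, and such that, for each constraint
and each $X\subseteq F$,
\begin{align}
 \widehat z(X)&\le(\tau+b)\,r_N(X),\label{eq:upper}\\
 \widehat z(F\setminus X)&\ge(\tau-b)\bigl(r_N(F)-r_N(X)\bigr).
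 \label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
We use induction on the sum of $2|F|-1$ over all constraints. Consider the
polytope of vectors in $[0,1]^A$ that satisfy all constraints and agree with
$y$ on its integral coordinates. We may replace $y$ by a vertex of this
polytope maximizing the inner product with $w$. For each constraint,
\begin{equation}\label{eq:exact}
 \widehat y(X)\le\tau r_N(X),\qquad
 \widehat y(F\setminus X)\ge\tau\bigl(r_N(F)-r_N(X)\bigr)
 \qquad(X\subseteq F).
\end{equation}
Put $U=\{e\in A:0<y_e<1\}$. If $U=\emptyset$, take $z=y$. This includes the
case in which there are no constraints. Assume that $U\ne\emptyset$.

Suppose first that some constraint has a set $\emptyset\ne Y\subsetneq F$
with $\widehat y(Y)=\tau r_N(Y)$. Replace it by two constraints with matroids
$N|Y$ and $N/Y$, keeping $\tau$ and the sign. The vector $y$ satisfies both,
each element lies in as many ground sets as before, and the induction
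parameter decreases by one. Take $z$ from the induction hypothesis. Adding
the inequalities~\eqref{eq:upper} for the two new constraints and
using~\eqref{eq:chain-rank} gives~\eqref{eq:upper} for the original one. If
$\tau\ge b$, then~\eqref{eq:lower} follows in the same way
from~\eqref{eq:chain-corank}. If $\tau<b$, then~\eqref{eq:lower} is trivial.

Suppose now that no constraint has such a set $Y$. A small change of the
coordinates in $U$ then preserves feasibility as long as it preserves $y(F)$
for every constraint. Since $y$ is a vertex, at least $|U|$ constraints have
ground sets meeting $U$. The sum of $|F\cap U|$ over all constraints is at
most $b|U|$, so one constraint has $|F\cap U|\le b$. Remove it, and take $z$
from the induction hypothesis.

It remains to check the removed constraint. The vectors $\widehat z$ and
$\widehat y$ differ only on $F\cap U$, so their sums over any set differ by
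at most $b$. Hence~\eqref{eq:exact} gives~\eqref{eq:upper} when $r_N(X)\ge1$,
and gives~\eqref{eq:lower} when $r_N(X)<r_N(F)$. If $r_N(X)=0$, then
$\widehat y$ vanishes on $X$, and so does $\widehat z$. If $r_N(X)=r_N(F)$,
then~\eqref{eq:lower} is trivial.
\end{proof}

For loopless matroids $M_1,\ldots,M_k$ on $E$ and $e\in A\subseteq E$, we
write $d_i^A(e)$ for the density of $e$ in $M_i|A$.

\begin{lemma}\label{lem:sample}
Let $A\subseteq E$ be nonempty, let $2k<K\le d$, and suppose that
$d_i^A(e)\le d$ for all $i\in[k]$ and $e\in A$. For every $w\in\RR^A$, there
is $Q\subseteq A$ with $w(Q)\ge\frac{K-2k}d\,w(A)$ such that, for every $i$,
the set $Q$ is $K$-thin in $M_i|A$ and $\frac1K\ind_Q\in P(M_i)$.
\end{lemma}

\begin{proof}
Put $p=\frac{K-2k}d\in(0,1)$ and $y_e=p$ for all $e\in A$. For each $i$ and
each part $F_j$ of the principal partition of $M_i|A$, introduce two
constraints with matroid $N_j$: a positive one with $\tau=p\delta_j$ and a
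negative one with $\tau=(1-p)\delta_j$. By~\eqref{eq:uniform}, the vector $y$
satisfies them. Apply \textbf{Lemma~\ref{lem:refinement}} with $b=2k$, and
write $z=\ind_Q$. Then $w(Q)\ge p\,w(A)$.

We have $p\delta_j+2k\le K$. Thus~\eqref{eq:upper} for the positive
constraints, summed over $j$ using~\eqref{eq:chain-rank}, gives
$\frac1K\ind_Q\in P(M_i)$. We also have $(1-p)\delta_j-2k\ge\delta_j-K$.
Thus~\eqref{eq:lower} for the negative constraints shows that $Q$ is $K$-thin
in $M_i|A$.
\end{proof}

\subsection{Removing one color class}

\begin{proof}[Proof of \textbf{Lemma~\ref{lem:potential}}]
Define $\Psi(A)\ge0$ by
\begin{equation}\label{eq:psi}
 s\,\Psi(A)^m=\sum_{i=1}^k\phi_{M_i}(A)=\sum_{i=1}^k\sum_{e\in A}d_i^A(e)^m.
\end{equation}
This function is nondecreasing by \textbf{Lemma~\ref{lem:integral}}. Every
density is at most $D$ by \textbf{Theorem~\ref{thm:edmonds}}(i), so
$\Psi(A)\le(kn/s)^{1/m}D=(1+\alpha)D$. Fix $A$ and write $\psi=\Psi(A)$.

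\par\smallskip\emph{Small potential.}
Suppose that $\psi<64km$. Let $A'$ consist of the elements $e\in A$ with
$d_i^A(e)\le128km$ for all $i$. By~\eqref{eq:psi},
$|A\setminus A'|\le s2^{-m}\le s$. By~\eqref{eq:uniform}
and~\eqref{eq:chain-rank}, the size of each $X\subseteq A'$ is at most
$128km$ times its rank in $M_i$. \textbf{Theorem~\ref{thm:edmonds}}(i) now
proves part~(i).

\par\smallskip
From now on, suppose that $\psi\ge64km$. Convexity of $t\mapsto t^m$ gives
$\psi^m-\Psi(A\setminus I)^m\le m\psi^{m-1}(\psi-\Psi(A\setminus I))$.
Together with \textbf{Lemma~\ref{lem:deletion}}, this shows that
\begin{equation}\label{eq:psi-drop}
 \psi-\Psi(A\setminus I)\ge\frac1{s\psi^{m-1}}
 \sum_{e\in I}\sum_{i=1}^k\bigl(d_i^A(e)-K\bigr)_+^m
\end{equation}
whenever $I$ is $K$-thin in every $M_i|A$.

\par\smallskip\emph{An element of large density.}
Suppose that $d_i^A(e)>\psi$ for some $i$ and $e$.
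Apply~\eqref{eq:psi-drop} with $I=\{e\}$ and $K=1$. Bernoulli's inequality
gives
\[
 \psi-\Psi(A-e)\ge\frac{(\psi-1)^m}{s\psi^{m-1}}
 \ge\frac{\psi-m}s\ge\frac{63km}s,
\]
so alternative~(a) holds.

\par\smallskip\emph{All densities at most $\psi$.}
In the remaining case we prove alternative~(b). Put
\[
 K=\sqrt{\frac{k\psi}m},\qquad u=4\sqrt{\frac{km}\psi}\le\frac12,\qquad
 w_e=\sum_{i=1}^k\bigl(d_i^A(e)-K\bigr)_+^m\quad(e\in A).
\]
Then $\frac{2k}K=\frac{2Km}\psi=\frac u2$. In particular, $K\ge8k$ and
$2K\le\psi$. Since $d\le(d-K)_++K$ for every real $d$, the triangle
inequality for the $\ell_m$-norm gives
\[
 s^{1/m}\psi\le w(A)^{1/m}+K(kn)^{1/m}\le w(A)^{1/m}+2Ks^{1/m}.
\]
Using Bernoulli's inequality again, we obtain
\begin{equation}\label{eq:total-weight}
 w(A)\ge s(\psi-2K)^m\ge s\psi^m\left(1-\frac u2\right).
\end{equation}
Take $Q$ from \textbf{Lemma~\ref{lem:sample}} with $d=\psi$.
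By~\eqref{eq:total-weight},
\begin{equation}\label{eq:sample-weight}
 \frac{w(Q)}K\ge\left(1-\frac u2\right)\frac{w(A)}\psi\ge(1-u)s\psi^{m-1}.
\end{equation}

Let $(E_c)_{c\in C}$ cover each element of $A$ at least $\pi|C|$ times. For
each $c$, apply \textbf{Proposition~\ref{prop:rounding}} to the restrictions
of the matroids to $Q\cap E_c$ and to the constant vector $\frac1K$. We
obtain a common independent set $I_c\subseteq Q\cap E_c$ with
$w(I_c)\ge\frac{w(Q\cap E_c)}{(k-1)K}$. As a subset of $Q$, it is $K$-thin in
every $M_i|A$. Equations~\eqref{eq:psi-drop} and~\eqref{eq:sample-weight}
therefore give
\[
 \frac1{|C|}\sum_{c\in C}\bigl(\psi-\Psi(A\setminus I_c)\bigr)
 \ge\frac1{s\psi^{m-1}}\cdot\frac{\pi\,w(Q)}{(k-1)K}
 \ge\frac{\pi(1-u)}{k-1}.
\]
This is~\eqref{eq:drift}.
\end{proof}

\section{Proof of \texorpdfstring{\textbf{Theorems~\ref{thm:main} and~\ref{thm:almost}}}{the main theorems}}\label{s:proof}

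\begin{proof}[Proof of \textbf{Theorem~\ref{thm:almost}}]
We may assume that $n=|E|\ge1$ and that every list has exactly
$q=\lceil(k-1+\varepsilon)D\rceil$ colors. Let $N\ge q$ be the total number
of colors in the lists. Put
\[
 \alpha=\frac\varepsilon{10k}\le\frac1{40},\qquad
 m=\left\lfloor\frac{\alpha^2D}{512k}\right\rfloor,\qquad
 T=\lfloor(1-\alpha)N\rfloor,\qquad \pi=\frac{(1-\alpha)q}N.
\]
We choose $c_k$ so large that $\alpha^2D\ge512k$ and
\begin{equation}\label{eq:parameters}
 \frac{34k}{\alpha^2}\exp\left(-\frac{\alpha^3D}{2048k}\right)\le\frac\eta2,
 \qquad
 \frac2\eta\exp\left(-\frac{\alpha^3D}2\right)\le\alpha.
\end{equation}
This is possible with $c_k$ depending only on $k$, because
$\alpha^3D\ge c_k(10k)^{-3}\log(1/\eta)$, $\alpha\ge\frac\eta{10k}$, and
$\eta\le\frac12$. In particular, $m\ge\frac{\alpha^2D}{1024k}$ and $m\ge1$.
Also $\alpha N\ge\alpha D\ge1$, so $T\ge(1-2\alpha)N$. Let $s$ and $\Psi$ be
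as in \textbf{Lemma~\ref{lem:potential}}.

\par\smallskip\emph{The coloring procedure.}
Order the $N$ colors uniformly at random. We maintain a set $A$ of elements
that are neither colored nor discarded, starting with $A=E$. At time
$j=0,1,\ldots$, the first $j$ colors have been revealed, and we perform the
following steps.
\begin{enumerate}[label=(\arabic*)]
\item Discard each $e\in A$ whose list has fewer than $\pi(N-j)$ unrevealed
colors.
\item While $\Psi(A)\ge64km$ and alternative~(a) of
\textbf{Lemma~\ref{lem:potential}} holds, discard an element given by~(a).
Let $A_j$ be the resulting set.
\item If $\Psi(A_j)<64km$ or $j=T$, stop and put $J=j$.
\item Otherwise alternative~(b) holds for $A_j$. Let $C$ be the set of
unrevealed colors, and put $E_c=\{e:c\in L(e)\}$. By step~(1), these sets
cover each element of $A_j$ at least $\pi|C|$ times. Choose sets $I_c$
satisfying~\eqref{eq:drift}. Reveal the next color $c$, give it to the
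elements of $I_c$, and set $A=A_j\setminus I_c$.
\end{enumerate}
Each color is used on at most one common independent set, so we obtain a
proper $L$-coloring of a subset of $E$.

\par\smallskip\emph{The stopping time.}
The function $G(\psi)=\psi+16\sqrt{km\psi}$ is nonnegative, increasing, and
concave on $[0,\infty)$. For $\psi\ge64km$ and $u=4\sqrt{km/\psi}\le\frac12$,
we have $(1-u)G'(\psi)=(1-u)(1+2u)\ge1$. Condition on the first $j$ colors,
and suppose that $j<J$. The next color is uniform in $C$, and discarding
elements does not increase $\Psi$. By~\eqref{eq:drift} and concavity, the
conditional expectation of $G(\Psi(A_j))-G(\Psi(A_{j+1}))$ is at least
$\frac\pi{k-1}$. Summing over $j$, we obtain
\begin{equation}\label{eq:time}
 \frac{\pi\,\EE J}{k-1}\le G((1+\alpha)D)
 \le(1+\alpha)D+16\sqrt{2kmD}\le(1+2\alpha)D.
\end{equation}
Since $q\ge(k-1)(1+10\alpha)D$, we also have
\[
 \frac{\pi T}{k-1}\ge(1-3\alpha)(1+10\alpha)D\ge(1+5\alpha)D.
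\]
Markov's inequality and~\eqref{eq:time} give
\begin{equation}\label{eq:late}
 \PP(J=T)\le\frac{1+2\alpha}{1+5\alpha}\le1-2\alpha.
\end{equation}

\par\smallskip\emph{The discarded elements.}
We have $\frac{q(N-T)}N\ge\alpha D$. By \textbf{Lemma~\ref{lem:order}}, a
given element is discarded in step~(1) with probability at most
$\exp(-\alpha^3D/2)$. By Markov's inequality and~\eqref{eq:parameters}, the
probability that step~(1) discards more than $\frac{\eta n}2$ elements in
total is at most $\alpha$. In view of~\eqref{eq:late}, we can fix an ordering
for which $J<T$ and step~(1) discards at most $\frac{\eta n}2$ elements.

Each discard in step~(2) decreases $\Psi$ by at least $\frac{63km}s$. The
value of $\Psi$ starts at no more than $2D$, never increases, and stays
nonnegative. Hence step~(2) discards at most
$\frac{2Ds}{63km}\le\frac{33s}{\alpha^2}$ elements in total. Since $J<T$, we
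have $\Psi(A_J)<64km$. Take $A'\subseteq A_J$ from
\textbf{Lemma~\ref{lem:potential}}(i), and discard the at most $s$ elements
of $A_J\setminus A'$. Using $\log(1+\alpha)\ge\frac\alpha2$
and~\eqref{eq:parameters}, we get
\[
 \frac{33s}{\alpha^2}+s\le\frac{34kn}{\alpha^2}\exp\left(-\frac{\alpha m}2\right)
 \le\frac{34kn}{\alpha^2}\exp\left(-\frac{\alpha^3D}{2048k}\right)
 \le\frac{\eta n}2.
\]
Thus at most $\eta n$ elements are discarded altogether.

\par\smallskip\emph{Completing the coloring.}
By step~(1), the number of unrevealed colors in the list of each element of
$A'$ is at least
\[
 \pi(N-J)\ge(1-\alpha)\alpha q\ge\frac{\alpha D}2
 \ge\frac{k\alpha^2D}2\ge(2k-1)\cdot128km.
\]
Since $\chi(M_i|A')\le128km$ for all $i$, \textbf{Theorem~\ref{thm:abgk}}
gives a proper $L$-coloring of $A'$ using only unrevealed colors. Every
element that was not discarded is now colored.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem~\ref{thm:main}}]
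The right-hand side of~\eqref{eq:main} increases with $D$, so we may assume
that $D=\max_i\chi(M_i)$. Then $1\le D\le n$. Put
\[
 \eta=\frac1{n^2},\qquad \varepsilon=\left(\frac{2c_k\log n}D\right)^{1/3}.
\]
We have $D=c_k\varepsilon^{-3}\log(1/\eta)$ and
$\varepsilon\ge D^{-1/3}\ge\eta$. In particular, $\varepsilon D\ge1$.

If $\varepsilon\le\frac12$, apply \textbf{Theorem~\ref{thm:almost}}. Since
$\eta n<1$, every element is colored, and hence
\[
 \chi_\ell(M_1,\ldots,M_k)\le\lceil(k-1+\varepsilon)D\rceil
 \le(k-1)D+2\varepsilon D.
\]
If $\varepsilon>\frac12$, then \textbf{Theorem~\ref{thm:abgk}} gives
$\chi_\ell(M_1,\ldots,M_k)\le(2k-1)D\le(k-1)D+2k\varepsilon D$. In both
cases, \eqref{eq:main} holds with $C_k=2k(2c_k)^{1/3}$.
\end{proof}

\end{document}
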